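\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}

\newcommand{\RS}{\operatorname{RS}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\title{Nondeterministic branching programs for majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How large must a nondeterministic branching program, or switching-and-rectifier network, be in order to compute the majority of $n$ bits? Razborov proved a lower bound of $\Omega(n\log\log\log^{*}n)$ in 1990, whereas the best constructions exceed $n$ by a power of $\log n$. We show that a power of $\log n$ is necessary: every such network has size $\Omega(n\sqrt{\log n}/\log\log n)$. The bound allows directed cycles and any number of unlabelled edges, and it extends to threshold, exact counting and modular counting functions.
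\end{abstract}

\maketitle

\section{Introduction}

One of the oldest problems in circuit complexity is to find the number of switches that are needed in order to count. It goes back to Shannon~\cite{Sh}, who showed that $O(n^2)$ contacts suffice for any symmetric function of $n$ variables. Lower bounds for these functions are hard to come by, because they have so few subfunctions that Ne\v{c}iporuk's method gives nothing superlinear.

We shall work in the following model. A \emph{switching-and-rectifier network}, or simply a \emph{network}, is a directed multigraph with two distinguished vertices $s$ and $t$, in which some edges are labelled by literals $x_i$ or $\overline{x_i}$. An edge is \emph{present} on an input $x\in\{0,1\}^n$ if it is unlabelled or its label is true, and $x$ is \emph{accepted} if the present edges contain a directed path from $s$ to $t$. The \emph{size} of a network is its number of labelled edges, and $\RS(f)$ is the least size of a network which accepts exactly $f^{-1}(1)$. Deterministic and nondeterministic branching programs are acyclic networks, and an undirected contact network becomes a network once each edge is doubled. Lower bounds on $\RS(f)$ therefore apply to all of these models. For more background, see the survey of Razborov~\cite{Ra2} and the book of Jukna~\cite{Ju}.

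The \emph{weight} of an input is its number of ones, and $\MAJ_n$ is the function that accepts the inputs of weight at least $n/2$. By counting modulo small primes, Lupanov~\cite{Lu} showed that size $O(n\log^2n/\log\log n)$ is enough to test whether the weight has a given value. Sinha and Thathachar~\cite{ST} constructed branching programs for majority which give
\[
\RS(\MAJ_n)=O\left(\frac{n\log^3n}{\log\log n\cdot\log\log\log n}\right).
\]
For deterministic programs, a power of $\log n$ is known to be necessary. Following a first superlinear bound of Pudl\'ak~\cite{Pu}, Babai, Pudl\'ak, R\"odl, and Szemer\'edi~\cite{BPRS} proved that such programs for $\MAJ_n$ have size $\Omega(n\log n/\log\log n)$. For programs of bounded width they obtained $\Omega(n\log n)$, as did Alon and Maass~\cite{AM}.

Far less has been established in the presence of nondeterminism. Grinchuk~\cite{Gr} obtained superlinear bounds for contact networks, and Razborov~\cite{Ra1} proved that
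\[
\RS(\MAJ_n)=\Omega(n\log\log\log^{*}n).
\]
Karchmer and Wigderson~\cite{KW} proved the same bound for span programs over $\mathbb{F}_2$. To our knowledge, Razborov's bound is still the best published one for networks. It leaves open whether nondeterminism removes the logarithmic cost of counting.

\begin{question}\label{q:main}
Is there an $\varepsilon>0$ such that $\RS(\MAJ_n)\ge n(\log n)^{\varepsilon}$ for all large $n$?
\end{question}

Our main result is that the answer is yes, and that any $\varepsilon<1/2$ will do.

\begin{theorem}\label{thm:maj}
We have
\[
\RS(\MAJ_n)=\Omega\left(\frac{n\sqrt{\log n}}{\log\log n}\right).
\]
\end{theorem}

Thus $\RS(\MAJ_n)=n(\log n)^{\Theta(1)}$. We do not determine the exponent of the logarithm, which now lies between $1/2$ and $3$. Theorem~\ref{thm:maj} is a special case of the following bound.

\begin{theorem}\label{thm:general}
Let $4\le r\le k\le n-4$ and $\kappa=\min\{k,n-k\}$. Suppose that $f\colon\{0,1\}^n\to\{0,1\}$ equals $1$ on all inputs of weight $k$ and $0$ on all inputs of weights $k-r,\dots,k-1$. Then, with an absolute implied constant,
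\[
\RS(f)=\Omega\left(n\cdot\min\left\{\frac{\sqrt{\log\kappa}}{\log\log\kappa},\ \frac{\log r}{\log\log r}\right\}\right).
\]
\end{theorem}

This covers threshold functions, the functions testing for an exact weight, and the functions testing whether the weight is divisible by a given number. We deduce it from a statement about networks in which no variable occurs often.

\begin{theorem}\label{thm:read}
There is an absolute constant $C$ such that the following holds for every integer $c\ge2$. Let $G$ be a network on $n$ variables in which every variable occurs on at most $c$ edges, and suppose that $\min\{k,n-k\}\ge2^{Cc^2\log^2c}$. If $G$ accepts every input of weight $k$, then it accepts an input of weight $k-d$ for some $1\le d\le2^{Cc\log c}$.
\end{theorem}

The proof ends with a cut-and-paste argument of the kind used in~\cite{AM,BPRS}. Suppose that two accepted inputs differ only on two sets of variables, and that their accepting paths can be cut at the same vertices into pieces, each of which avoids one of the two sets. Then the pieces can be exchanged. The difficulty is that an accepting path may depend on the input in an arbitrary way, and even a short piece of it may read variables from both sets. We therefore generate the input by a branching process. We show that a piece which is unlikely to meet a random continuation of the process can almost always be replaced by one which completely avoids the variables chosen last. This step is a disjoint events argument in the style of Hansel~\cite{Ha} and of Katona and Szemer\'edi~\cite{KS}.

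\section{Organization and notation}\label{sec:notation}

In Section~\ref{sec:boxes}, we arrange the variables into a hierarchy adapted to the network. In Section~\ref{sec:trees}, we define our random input and prove the replacement lemma just described. In Section~\ref{sec:cutting}, we cut an accepting path into pieces to which this lemma applies. Theorems~\ref{thm:maj}, \ref{thm:general} and~\ref{thm:read} are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} contains some open problems.

All logarithms are to base $2$ unless written $\ln$, and $[m]=\{1,\dots,m\}$. Walks and paths are directed and may have no edges, and a path has no repeated vertex. Given an integer $c\ge2$, we set
\begin{gather*}
\eta=10^{-4}c^{-2},\qquad T=20\eta^{-2},\qquad K=30T,\qquad D=(T+2)^{1000c},\\
h=12\lceil\log D\rceil,\qquad q=h^6,\qquad R=2^hKD,\qquad M=q^{6ch}.
\end{gather*}
Note that $\log D=O(c\log c)$ and $\log M=O(c^2\log^2c)$. We shall use the inequalities $h\ge10^4c$ and $h^{10}\le R\le4^h$ without comment.

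Throughout Sections~\ref{sec:boxes}--\ref{sec:cutting}, $G$ is a network which accepts every input of weight $k$. We fix a \emph{base input} of weight $k$ and a set $V$ of $M$ disjoint \emph{pairs} of variables, each consisting of a variable with base value $0$ and a variable with base value $1$. An edge \emph{belongs} to a pair if it is labelled by a literal of one of its two variables, and we assume that at most $c$ edges belong to each pair. A walk \emph{reads} a pair if it uses an edge belonging to that pair, and \emph{avoids} a set of pairs if it reads none of them. For a path $\pi$ and $U\subseteq V$, we write $|\pi|_U$ for the number of edges of $\pi$ belonging to pairs in $U$. Thus $|\pi|_U\le c|U|$.

For a set $F$ of variables, $G_F$ is the graph of edges which are present when the variables in $F$ are flipped from their base values. We number the edges of $G_\emptyset$ belonging to each pair by distinct elements of $[c]$, called \emph{types}. The edge of type $\alpha$, if there is one, is the \emph{$\alpha$-edge} of the pair.

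\section{Partitioning the variables}\label{sec:boxes}

In this section, we build a rooted tree of depth $h$ whose nodes are non-empty subsets of $V$, called \emph{boxes}. The root is $V$, and the children of each box of depth less than $h$ partition that box. In each box $U$, some types are \emph{tracked}. A tracked type $\alpha$ comes with a \emph{track}, which is a path in $G_\emptyset$ containing the $\alpha$-edge of every pair in $U$. No type is tracked in the root.

Let $U$ be a box of depth less than $h$. For every type $\alpha$ tracked in $U$, cut its track into $q$ consecutive subpaths $\sigma$ with $|\sigma|_U\le\lceil c|U|/q\rceil$. We call these the \emph{$\alpha$-cells} of $U$. Also, order the pairs of $U$ by the positions of their $\alpha$-edges on the track, and cut this order into $q^2$ intervals of size at most $\lceil|U|/q^2\rceil$. We call these the \emph{$\alpha$-slabs} of $U$. The children of $U$ are obtained in two steps.

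\begin{enumerate}
\item Partition $U$ into classes according to the following information about a pair $v$: for every tracked type $\alpha$, the $\alpha$-slab containing $v$ and, for every type $\alpha'$, the $\alpha$-cell containing the $\alpha'$-edge of $v$, or the fact that there is no such cell. In each class, every type $\alpha$ tracked in $U$ remains tracked, and its new track is the $\alpha$-cell containing the $\alpha$-edges of the class.

\item Call a path $\pi$ in $G_\emptyset$ \emph{short} if $|\pi|_{U'}\le R^{-4}|U'|$ whenever $U'$ is $U$ or an ancestor of $U$. Suppose that a type $\alpha$ is not tracked in a non-empty class $X$, and that some short path contains the $\alpha$-edges of at least $R^{-10}|X|$ pairs of $X$. Then \emph{split off} these pairs from $X$ as a new class, which inherits the tracks of $X$ and has this path as the track of $\alpha$. Repeat this, in old and new classes, for as long as possible.
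\end{enumerate}
The non-empty classes at the end are the children of $U$. We call a box \emph{large} if it has at least $R^8$ elements.

\begin{lemma}\label{lem:count}
There are at most $q^{5ch}$ boxes of depth $h$.
\end{lemma}

\begin{proof}
We encode the sequence of choices leading from the root to such a box. First, at most $1+R^{10}\ln M\le R^{11}$ classes are split off from any one class. The sequence passes to a split-off class at most $c$ times, since a new type becomes tracked each time. Recording the depth and the index of each such class gives at most
\[
(hR^{11}+1)^c\le R^{12c}\le q^{ch}
\]
possibilities. Secondly, for each $\alpha$ and each depth less than $h$ at which $\alpha$ is tracked, we record the $\alpha$-slab, and the $\alpha$-cell of the $\alpha$-edges. This gives at most $q^{3ch}$ possibilities.

Finally, for each $\alpha\ne\alpha'$, we record the first such depth, if any, at which the $\alpha'$-edges do not lie in the same $\alpha$-cell as the $\alpha$-edges, together with the $\alpha$-cell, if any, in which they do lie. At all greater depths the track of $\alpha$ does not contain these edges, so nothing more needs to be recorded. This gives at most $(h(q+1)+1)^{c^2}\le q^{ch}$ possibilities. These data determine the box.
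\end{proof}

The next lemma collects the other properties of boxes that we need.

\begin{lemma}\label{lem:boxes}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $U$ is a large box of positive depth and $\alpha$ is not tracked in $U$, then every path in $G_\emptyset$ contains the $\alpha$-edges of at most $3chR^{-6}|U|$ pairs of $U$.
\item Every cell $\sigma$ satisfies $|\sigma|_V\le R^{-4}|V|$.
\item Let $\sigma$ be a cell of a large box $U$, and let $U'$ be $U$ or an ancestor of $U$. Then either $|\sigma|_{U'}\le R^{-4}|U'|$, or the children of $U'$ containing a pair read by $\sigma$ have total size at most $2c|U'|/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), cut the path greedily into maximal subpaths which are short in the sense of the step that created $U$. Single edges are short, as the ancestors of $U$ are large. Each subpath $\pi$ but the last satisfies $|\pi|_{U'}\ge R^{-4}|U'|/2$ for one of the at most $h$ ancestors $U'$. Hence there are at most $1+2chR^4\le3chR^4$ subpaths. By step (2), each contains the $\alpha$-edges of fewer than $R^{-10}|U|$ pairs of $U$.

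Now let $\sigma$ be an $\alpha$-cell of $U$. If $\alpha$ is not tracked in an ancestor $U'$, then $\sigma$ lies in a track introduced below $U'$, and so $|\sigma|_{U'}\le R^{-4}|U'|$. In particular, (ii) holds. If $\alpha$ is tracked in $U'$, then $\sigma$ lies in an $\alpha$-cell $\sigma'$ of $U'$. By step (1), $\sigma'$ reads either all or none of the pairs in any child of $U'$. Since $|\sigma'|_{U'}\le2c|U'|/q$ when $U$ is large, (iii) follows.
\end{proof}

\section{Random trees}\label{sec:trees}

We define a \emph{random tree at a box $U$} recursively. If $U$ has depth $h$, the tree is a single leaf. This leaf carries the box $U$, a sequence of $D$ independent uniformly random elements of $U$, called its \emph{entries}, and an independent uniformly random \emph{count} in $\{-D,\dots,D\}$. If $U$ has smaller depth, the root of the tree carries $U$ and has $j$ ordered subtrees with probability $2^{-j}$, for $j\ge1$. These subtrees are independent \emph{random branches below $U$}, where such a branch is obtained by choosing a child $X$ of $U$ with probability $|X|/|U|$ and taking a random tree at $X$.

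The \emph{shape} of a tree is its underlying ordered rooted tree. Given the shape of a random tree at $U$, or of a random branch below $U$, every entry is uniformly distributed on $U$, and the counts are independent of the boxes and entries. The expected number of leaves is at most $2^h$, so the expected number of entries is at most $R$.

A leaf with count $a\ge0$ flips the variable of base value $0$ in each of its first $a$ entries. A leaf with count $a<0$ flips the variable of base value $1$ in each of its first $|a|$ entries. We write $F(\tau)$ for the set of variables flipped by at least one leaf of a tree $\tau$.

\subsection{Light walks}

Let $\tau$ be a tree at $V$. Its \emph{spine} is the path from its root to its last leaf. Let $U_0,\dots,U_h$ be the boxes on the spine, and let $L(\tau)$ be the set of entries of the last leaf. For a walk $Q$ and $0\le i<h$, let $\beta_i(\tau,Q)$ be the probability that $Q$ reads some entry of a new random branch below $U_i$, and put
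\[
\beta(\tau,Q)=\frac1h\sum_{i=0}^{h-1}\beta_i(\tau,Q).
\]
We say that $Q$ is \emph{light for $\tau$} if $\beta(\tau,Q)\le1/4$. Given a set $F_0$ of variables and two vertices $u,u'$, we call $\tau$ \emph{bad for $(F_0,u,u')$} if $G_{F_0\cup F(\tau)}$ contains a walk from $u$ to $u'$ which is light for $\tau$, but no walk from $u$ to $u'$ which avoids $L(\tau)$.

\begin{lemma}\label{lem:light}
For any fixed $F_0$, $u$ and $u'$, a random tree at $V$ is bad for $(F_0,u,u')$ with probability at most $(5/8)^h$.
\end{lemma}

\begin{proof}
For each bad tree $\tau$, fix a light walk $Q_\tau$ from $u$ to $u'$ in $G_{F_0\cup F(\tau)}$. Let $E_\tau$ be the set of trees obtained from $\tau$ by appending, after the existing subtrees at each non-leaf node of the spine, any number of branches whose entries are avoided by $Q_\tau$. Writing $\beta_i=\beta_i(\tau,Q_\tau)$, we have
\[
\PP(E_\tau)=\PP(\tau)\prod_{i=0}^{h-1}\sum_{j\ge0}\left(\frac{1-\beta_i}{2}\right)^j
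=\PP(\tau)\prod_{i=0}^{h-1}\frac{2}{1+\beta_i}\ge\left(\frac85\right)^h\PP(\tau),
\]
by the inequality of arithmetic and geometric means. It therefore suffices to show that the sets $E_\tau$ are pairwise disjoint.

Suppose that a tree $\rho$ lies in $E_\tau\cap E_{\tau'}$, where $\tau\ne\tau'$. Each of $\tau$ and $\tau'$ consists of an initial segment of the leaves of $\rho$ together with their ancestors. We may thus assume that $\tau$ has fewer leaves than $\tau'$. The walk $Q_\tau$ avoids the entries of every leaf of $\rho$ outside $\tau$. Hence $Q_\tau$ is a walk in $G_{F_0\cup F(\tau')}$, and it avoids $L(\tau')$. This contradicts the assumption that $\tau'$ is bad.
\end{proof}

\subsection{The random input}

Let $\tau_1,\dots,\tau_K$ be independent random trees at $V$, and let $U^w_0,\dots,U^w_h$ be the boxes on the spine of $\tau_w$. Put $F=F(\tau_1)\cup\dots\cup F(\tau_K)$, and let $S$ be the sum of all the counts. If all entries are distinct, then flipping $F$ gives an input of weight $k+S$. Write $p_0=\PP(S=0)$.

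We call the shapes and counts of the $K$ trees \emph{admissible} if $S=0$, there are at most $R^3$ entries in total, and every spine node has at most $h^2$ subtrees.

\begin{lemma}\label{lem:sum}
We have $\PP(S=j)\le p_0$ for every $j$, and $p_0\ge1/\bigl(9D\sqrt{2^hK}\bigr)$. Moreover, the shapes and counts are admissible with probability at least $0.9p_0$.
\end{lemma}

\begin{proof}
As $K$ is even, $S$ is the sum of two independent copies of a symmetric random variable $Y$. So $p_0=\sum_i\PP(Y=i)^2$, and the first statement follows from the Cauchy--Schwarz inequality. The variance of $Y$ is at most $\theta^2$, where $\theta=D\sqrt{2^hK}$. By Chebyshev's inequality, $Y$ lies in a fixed set of at most $5\theta$ integers with probability at least $3/4$. Hence $p_0\ge(3/4)^2/(5\theta)\ge1/(9\theta)$.

The expected total number of entries is $R$, so there are more than $R^3$ with probability at most $R^{-2}$. Some spine node has more than $h^2$ subtrees with probability at most $Kh2^{-h^2}\le R^{-2}$. Finally, $2R^{-2}\le p_0/10$, since $\theta\le R$.
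\end{proof}

\section{Cutting an accepting path}\label{sec:cutting}

We shall cut an accepting path using a small random set of vertices. Sampling vertices in order to hit long paths is a standard device (see, e.g., Ullman and Yannakakis~\cite{UY}). Here the sampled vertices need not lie on the path, and we reach them by detours along cells.

A \emph{token} is a quadruple $z=(w,i,\alpha,v)$ with $w\in[K]$, $0\le i<h$, $\alpha\in[c]$ and $v\in U^w_i$. Let $\lambda$ be the distribution on tokens obtained by choosing $w$, $i$, $\alpha$ uniformly and then $v$ uniformly from $U^w_i$. Let $\lambda_w$ be $\lambda$ conditioned on the first coordinate being $w$. If $\alpha$ is tracked in $U^w_i$, we write $e(z)$ for the $\alpha$-edge of $v$, $u(z)$ for the tail of $e(z)$, and $\sigma(z)$ for the $\alpha$-cell of $U^w_i$ containing $e(z)$. Otherwise, $u(z)=s$ and $\sigma(z)$ has no edges.

Given the trees, let $z_1,z_2,\dots$ be independent tokens with distribution $\lambda$, and put
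\[
Z=\{s,t,u(z_1),\dots,u(z_T)\}.
\]
Finally, let $A$ and $B$ be uniformly random elements of $[K]$, independent of each other and of everything else. We say that the indices are \emph{separate} if $A\neq B$ and neither is the first coordinate of any of $z_1,\dots,z_T$.

\begin{proposition}\label{prop:cut}
Conditionally on any admissible shapes and counts, the following holds with probability at least $1/2$. All entries are distinct, the indices are separate, and there are vertices $s=u_0,u_1,\dots,u_p=t$ in $Z$ and walks $W_\ell$ from $u_{\ell-1}$ to $u_\ell$ in $G_F$, for $\ell\in[p]$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item every $W_\ell$ is light for $\tau_A$ or for $\tau_B$;
\item all but at most $480c$ of the walks $W_\ell$ are light for $\tau_B$.
\end{enumerate}
\end{proposition}

\begin{proof}
All probabilities in this proof are conditional on the shapes and counts. Let $\mathcal E$ be the event that all boxes in the trees are large and all entries are distinct. The box of a leaf is distributed as the box of depth $h$ containing a uniformly random pair. By Lemma~\ref{lem:count}, it fails to be large with probability at most $R^8q^{5ch}/M\le R^{-4}$. Given large boxes, two entries coincide with probability at most $R^{-8}$. Hence $\mathcal E$ fails with probability at most $2/R$. The indices fail to be separate with probability at most $(2T+1)/K<0.07$.

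Call a cell \emph{broken} if it reads an entry of one of the trees, and \emph{intact} otherwise. Intact cells are paths in $G_F$. If $U^w_i$ is large and $\alpha$ is tracked in it, let $b_{w,i,\alpha}$ be the proportion of pairs in $U^w_i$ whose $\alpha$-edge lies in a broken $\alpha$-cell. Otherwise, let $b_{w,i,\alpha}=0$. Put $b_w=\frac1h\sum_{i<h}\sum_\alpha b_{w,i,\alpha}$. We first show that the cells interfere very little with the trees.

\begin{claim}\label{cl:cells}
Outside an event of probability at most $0.01$, if the indices are separate, then $b_w\le0.01$ and $\beta(\tau_w,\sigma(z_j))\le0.01$ for all $w\in\{A,B\}$ and $j\in[T]$.
\end{claim}

\begin{proof}
Fix $w$ and $i<h$, condition on $U^w_0,\dots,U^w_i$ with $U^w_i$ large, and let $\sigma$ be a cell of $U^w_i$. Every leaf of $\tau_w$ lies either in a subtree leaving the spine at a depth less than $i$, or in one of the subtrees of the spine node of depth $i$. There are at most $h^3$ such subtrees. Each is a random branch, of prescribed shape and with at most $R^3$ entries, below one of $U^w_0,\dots,U^w_i$. By Lemma~\ref{lem:boxes}(iii), it has an entry read by $\sigma$ with probability at most $\max\{1/R,2c/q\}=2c/q$. By Lemma~\ref{lem:boxes}(ii), $\sigma$ reads an entry of another tree with probability at most $1/R$. So $\sigma$ is broken with probability at most $4ch^3/q$, and therefore $\EE b_w\le4c^2/h^3\le10^{-8}$.

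Next, suppose that $w$ is not the first coordinate of $z_j$, so that $\tau_w$ is independent of $\sigma(z_j)$. Averaged over $\tau_w$, each entry of a random branch below $U^w_i$ is uniform on $V$. Lemma~\ref{lem:boxes}(ii) then gives $\EE\beta(\tau_w,\sigma(z_j))\le R\cdot R^{-4}$. The claim follows from Markov's inequality and a union bound.
\end{proof}

From now on, fix trees satisfying $\mathcal E$. As $S=0$, the input has weight $k$, and we may fix a path $P$ from $s$ to $t$ in $G_F$. For a subpath $Q$ of $P$, let $H(Q)$ be the set of tokens $z$ such that $e(z)$ is defined, $\sigma(z)$ is intact, and $Q$ contains both an edge of $\sigma(z)$ at or before $e(z)$ and an edge of $\sigma(z)$ at or after $e(z)$. Here `before' and `after' refer to the order on $\sigma(z)$, and the two edges may coincide. The measure of $H(Q)$ controls whether $Q$ is light.

\begin{claim}\label{cl:hull}
For every subpath $Q$ of $P$ and every $w\in[K]$, we have
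\[
\beta(\tau_w,Q)\le c\,\lambda_w(H(Q))+b_w+0.01.
\]
\end{claim}

\begin{proof}
Let $1\le i<h$ and $U=U^w_i$. Call a pair in $U$ \emph{exceptional} if it is an entry of one of the trees, or if $Q$ contains its $\alpha$-edge for some $\alpha$ not tracked in $U$. Every edge of $Q$ outside $G_\emptyset$ belongs to an entry, so deleting these edges leaves at most $cR^3+1$ paths in $G_\emptyset$. By Lemma~\ref{lem:boxes}(i), the number of exceptional pairs is at most
\[
R^3+c(cR^3+1)\cdot3chR^{-6}|U|\le R^{-2}|U|.
\]
Thus a random branch below $U$ has an exceptional entry with probability at most $1/R$.

If $Q$ reads some other entry of the branch, then the child $X$ of $U$ chosen by the branch contains a pair whose $\alpha$-edge lies on $Q$, for some $\alpha$ tracked in $U$. Put
\[
I_\alpha=\{v\in U:(w,i,\alpha,v)\in H(Q)\}.
\]
Either the $\alpha$-cell containing all the $\alpha$-edges of $X$ is broken, or the $\alpha$-slab containing $X$ meets $I_\alpha$. The first event has probability $b_{w,i,\alpha}$. The set $I_\alpha$ is a union of at most $q$ intervals in the order given by the track, one for each cell. So the slabs meeting it have total size at most $|I_\alpha|+2q\lceil|U|/q^2\rceil\le|I_\alpha|+4|U|/q$. It follows that
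\[
\beta_i(\tau_w,Q)\le\frac1R+\sum_{\alpha\text{ tracked in }U}\left(\frac{|I_\alpha|}{|U|}+b_{w,i,\alpha}+\frac4q\right).
\]
Now average over $i$, using $\beta_0\le1$ and $1/h+1/R+4c/q\le0.01$.
\end{proof}

We now cut $P$. For $z\in H(P)$, the \emph{exit} of $z$ is the edge that comes last on $P$ among the edges of $\sigma(z)$ at or after $e(z)$. Note that the exit of a token in $H(Q)$ cannot precede $Q$ on $P$. Note also that adding one edge to $Q$ affects at most one cell for each $(w,i,\alpha)$, and so increases $\lambda(H(Q))$ by at most $2c/q\le\eta$.

Put $P_1=P$ and $u_0=s$. At step $\ell$, we are given a final subpath $P_\ell$ of $P$. If $\lambda(H(P_\ell))<\eta$, we put $Q_\ell=P_\ell$, $u_\ell=t$ and $p=\ell$, and stop. Otherwise, let $Q_\ell$ be the shortest initial subpath of $P_\ell$ with $\lambda(H(Q_\ell))\ge\eta$. Examine the tokens of $z_1,z_2,\dots$ not examined so far, in order, until one is found in $H(Q_\ell)$. Call it $\zeta_\ell$, put $u_\ell=u(\zeta_\ell)$, and let $P_{\ell+1}$ be the part of $P$ after the exit of $\zeta_\ell$. As $P_{\ell+1}$ is shorter than $P_\ell$, the process stops almost surely. We have $\lambda(H(Q_\ell))\le2\eta$ for every $\ell$.

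The walk $W_\ell$ is defined as follows. If $\ell>1$, it first follows $\sigma(\zeta_{\ell-1})$ from $u_{\ell-1}$ through the exit of $\zeta_{\ell-1}$, arriving at the start of $Q_\ell$. If $\ell=p$, it then follows $Q_\ell$ to $t$. If $\ell<p$, it follows $Q_\ell$ to the tail of an edge of $\sigma(\zeta_\ell)$ at or before $e(\zeta_\ell)$, and then follows $\sigma(\zeta_\ell)$ to $u_\ell$. So $W_\ell$ lies in the union of $Q_\ell$ and at most two intact cells, and in particular it is a walk in $G_F$.

\begin{claim}\label{cl:steps}
We have $\EE(p-1)\le2/\eta$, and the expected number of tokens examined is at most $2/\eta^2$.
\end{claim}

\begin{proof}
For $\ell<p$, let $J_\ell$ be the set of tokens in $H(Q_\ell)$ whose exit is no later than that of $\zeta_\ell$. These tokens lie in no later $H(Q_{\ell'})$, so the sets $J_\ell$ are disjoint. Given the earlier steps, $\zeta_\ell$ has distribution $\lambda$ conditioned on $H(Q_\ell)$. By symmetry between two independent tokens with this distribution, the conditional expectation of $\lambda(J_\ell)$ is at least $\lambda(H(Q_\ell))/2\ge\eta/2$. Since $\sum_\ell\lambda(J_\ell)\le1$, the first bound follows. Each step but the last examines at most $1/\eta$ tokens in conditional expectation, which gives the second.
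\end{proof}

By Claim~\ref{cl:steps}, more than $T$ tokens are examined with probability at most $0.1$. Say that $\ell$ is \emph{heavy for $w$} if $\lambda_w(H(Q_\ell))>1/(8c)$. Each $\ell$ is heavy for a proportion at most $16c\eta$ of the $w\in[K]$. As $A$ and $B$ are independent of the process and $\EE p\le3/\eta$, the probability that some $\ell$ is heavy for both $A$ and $B$ is at most
\[
\frac3\eta\,(16c\eta)^2=768c^2\eta<0.08.
\]
Likewise, the expected number of $\ell$ which are heavy for $B$ is at most $48c$, so there are more than $480c$ with probability at most $0.1$.

The events excluded so far have total probability at most $2/R+0.07+0.01+0.1+0.08+0.1<1/2$. Suppose that none of them occurs. Then every $u_\ell$ lies in $Z$. Moreover, if $w\in\{A,B\}$ and $\ell$ is not heavy for $w$, then Claims~\ref{cl:cells} and~\ref{cl:hull} give
\[
\beta(\tau_w,W_\ell)\le\beta(\tau_w,Q_\ell)+0.02\le\tfrac18+0.04<\tfrac14.
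\]
This proves (i) and (ii).
\end{proof}

\section{Deducing the main results}\label{sec:proofs}

It remains to combine Lemma~\ref{lem:light} with Proposition~\ref{prop:cut} and to exchange pieces between two accepting paths.

\begin{proof}[\textbf{Proof of Theorem}~\ref{thm:read}]
Any two variables occur on at most $2c$ edges in total. Replacing $c$ by $2c$, and recalling that $\log M=O(c^2\log^2c)$ and $\log D=O(c\log c)$, we may assume that we are in the setting of Section~\ref{sec:notation}. Suppose for a contradiction that $G$ accepts no input of weight $k-d$ with $1\le d\le2D$.

Write $L_A=L(\tau_A)$ and $L_B=L(\tau_B)$. A \emph{signature} of an outcome of our experiment is a sequence $s=y_0,y_1,\dots,y_{960c+1}=t$ of vertices of $Z$ such that, for every $0\le j\le960c$, the graph $G_F$ contains a walk from $y_j$ to $y_{j+1}$ which avoids $L_B$ if $j$ is even and avoids $L_A$ if $j$ is odd. Call an outcome \emph{good} if $S=0$, $A\ne B$, all entries are distinct, and it has a signature. We bound the probability of a good outcome from both sides.

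Condition on $A$, $B$ and the first coordinates of $z_1,\dots,z_T$, with the indices separate. For $w\in\{A,B\}$, the tree $\tau_w$ is then independent of the pair formed by $Z$ and $F_w=\bigcup_{w'\ne w}F(\tau_{w'})$. By Lemma~\ref{lem:light}, the probability that the indices are separate and $\tau_w$ is bad for $(F_w,u,u')$, for some $w\in\{A,B\}$ and $u,u'\in Z$, is at most $2(T+2)^2(5/8)^h$. Since $(5\sqrt2/8)^6<1/2$, we have $(5\sqrt2/8)^h\le D^{-2}$. Lemma~\ref{lem:sum} now gives
\[
2(T+2)^2(5/8)^h\le18(T+2)^2\sqrt K\,D^{-1}p_0\le0.1p_0.
\]

By Lemma~\ref{lem:sum} and Proposition~\ref{prop:cut}, it follows that with probability at least $0.45p_0-0.1p_0$ we have $S=0$, the conclusion of the proposition holds, and neither tree is bad in this sense. In that case, replace each $W_\ell$ which is light for $\tau_B$ by a walk in $G_F$ with the same ends that avoids $L_B$. The at most $480c$ other walks are light for $\tau_A$, and we replace them by walks that avoid $L_A$. Concatenating consecutive walks of the first kind, and inserting walks with no edges where necessary, we obtain a signature. Hence
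\begin{equation}\label{eq:lower}
\PP(\text{good})\ge0.35p_0.
\end{equation}

For the upper bound, condition on everything except the counts $a$ and $b$ of the last leaves of $\tau_A$ and $\tau_B$. We may assume that $A\ne B$ and that all entries are distinct. Then $Z$, $L_A$, $L_B$ and $S'=S-a-b$ are fixed, while $(a,b)$ is uniform on $\{-D,\dots,D\}^2$.

We claim that no two good values of $(a,b)$ share a signature. Suppose that $(a,b)$ and $(a',b')$ do. As $a+b=a'+b'=-S'$, we may assume that $b'<b$. Consider the input corresponding to $(a,b')$. It differs from the input for $(a,b)$ only within $L_B$, so the walks for $(a,b)$ with $j$ even are present on it. It differs from the input for $(a',b')$ only within $L_A$, so the walks for $(a',b')$ with $j$ odd are present on it too. This input is therefore accepted. Its weight is $k-(b-b')$ with $1\le b-b'\le2D$, contrary to our assumption.

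So at most $(T+2)^{960c}\le D/100$ values of $(a,b)$ are good, and none is good unless $|S'|\le2D$. This last condition implies $|S|\le4D$, which has probability at most $(8D+1)p_0$ by Lemma~\ref{lem:sum}. Therefore
\[
\PP(\text{good})\le\frac{D/100}{(2D+1)^2}\,(8D+1)p_0\le0.02p_0,
\]
contradicting~\eqref{eq:lower}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem}~\ref{thm:general}]
The function $f$ depends on all its variables, so $\RS(f)\ge n$. Put $c=\lceil2\RS(f)/n\rceil$, so that $2\le c\le3\RS(f)/n$, and put $m=\lfloor\kappa/2\rfloor$. In a smallest network for $f$, at least $n/2\ge2m$ variables occur on at most $c$ edges each. Keep $2m$ of these variables, set $k-m$ of the others to $1$, and set the rest to $0$. The resulting network accepts every input of weight $m$, and no input of weight $m-d$ with $1\le d\le r$. By Theorem~\ref{thm:read}, either $m<2^{Cc^2\log^2c}$ or $r<2^{Cc\log c}$. In the first case $c=\Omega(\sqrt{\log\kappa}/\log\log\kappa)$, and in the second $c=\Omega(\log r/\log\log r)$.
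\end{proof}

\begin{proof}[\textbf{Proof of Theorem}~\ref{thm:maj}]
Apply Theorem~\ref{thm:general} with $r=k=\lceil n/2\rceil$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:maj} and the construction in~\cite{ST} give
\[
n(\log n)^{1/2-o(1)}\le\RS(\MAJ_n)\le n(\log n)^{3}
\]
for all large $n$. The square root arises because our hierarchy has about $c\log c$ levels, and each level refines up to $c$ different orders. We do not believe that this loss is necessary.

\begin{conjecture}
$\RS(\MAJ_n)=\Omega(n\log n)$.
\end{conjecture}

For the function $E_n$ which accepts exactly the inputs of weight $\lfloor n/2\rfloor$, Theorem~\ref{thm:general} gives the same lower bound as for majority, while Lupanov's construction gives a smaller upper bound. It would be very interesting to know whether that construction is optimal.

\begin{question}
Is $\RS(E_n)=\Theta(n\log^2n/\log\log n)$?
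\end{question}

Finally, our proof relies on the fact that a certificate of acceptance is a path, which can be cut at single vertices and rerouted. It therefore says nothing about the span programs considered in~\cite{KW}.

\begin{question}
Is there an $\varepsilon>0$ such that, for all large $n$, every span program over $\mathbb F_2$ computing $\MAJ_n$ has size at least $n(\log n)^\varepsilon$?
\end{question}

\end{document}
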